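\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QF}{\mathcal{QF}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Ext}{\operatorname{Ext}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title{Entropy, circle packings and critical quasi-Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Bowen, the Hausdorff dimension of the limit set attains its minimum on quasi-Fuchsian space exactly along the Fuchsian locus. It has been an open question whether this function has any other critical point. We show that it does, for closed surfaces of infinitely many genera. The examples cover quasi-Fuchsian orbifolds at which the dimension has a local minimum, with value as close to $2$ as desired. Following an idea of Sanders, we compare the intrinsic growth of a surface with the orbit growth of the ambient Kleinian group. The resulting length estimate confines a subgroup to a region of its character variety that cannot be left without raising the dimension.
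\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus at least two, and let $\QF(S)$ be its space of marked quasi-Fuchsian groups. The Hausdorff dimension of the limit set, which is also the entropy of the geodesic flow, defines a function
\[
\delta:\QF(S)\longrightarrow[1,2).
\]
Ruelle \cite{RUE82} proved that $\delta$ is real analytic, and Bowen \cite{BOW79} proved that it equals $1$ only on the Fuchsian locus. Its Hessian along that locus was studied by Bridgeman--Taylor \cite{BT08} and McMullen \cite{MCM08}.

The question considered here is whether every critical point of $\delta$ is Fuchsian. The known results point toward a positive answer. Bridgeman \cite{BRI10} showed that the Hessian at any critical point is positive definite on a half-dimensional subspace, so there are no local maxima. Recently Bridgeman--Canary--Sambarino \cite{BCS26} described an explicit neighborhood of the Fuchsian locus which contains no other critical point. We show that the answer is negative.

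\begin{theorem*}
For every $\eps>0$ there are a closed oriented surface $S$ and a critical point $\rho\in\QF(S)$ of $\delta$ with $\delta(\rho)>2-\eps$. In particular, $\rho$ is not Fuchsian.
\end{theorem*}

Critical points lift to finite covers, so this happens in infinitely many genera. They are obtained from local minima.

\begin{theorem*}
For every $\eps>0$ there is a punctured surface $F$ of finite type such that $\delta$ has a local minimum on $\QF(F)$ with value greater than $2-\eps$. The same holds for the closed orbifold obtained by replacing the punctures with cone points of any sufficiently large order.
\end{theorem*}

Our starting point is Sanders' proof of Bowen's theorem \cite{SAN14}. He observed that the intrinsic entropy of a $\pi_1$-injective minimal surface is at most the dimension of the limit set, so that an upper bound on the dimension restricts the geometry of the surface. We apply this comparison to graphs cut out of a pleated surface. It shows that the boundary of a subsurface $W\subset F$ has length $O(\sqrt{|\chi(F)|})$, provided that most of it stays in a bounded part of the $\pi_1(W)$-cover.

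We use this estimate as a constraint on the free group $\pi_1(W)$. First we build a free Kleinian group from a circle packing. This group is \emph{locked}: one cannot leave a certain neighborhood of it without either opening a cusp or raising the dimension. Next we identify a nearby Schottky group with $\pi_1(W)$, in such a way that opening any cusp by a definite amount would make $\partial W$ too long. The dimension is then forced to rise along every path out of the neighborhood, and we minimize inside it.

Several other ideas are borrowed. Interlocking limit sets were suggested by Bromberg's work on punctured torus groups \cite{BRO11}. The cross ratios in \S\ref{sec:cross} are those of Kojima--Mizushima--Tan \cite{KMT03}. Sliding handles along long paths is the mechanism behind the distortion of the handlebody group \cite{HH12}. The behavior of the dimension when a cusp is opened refines the continuity theorems of \cite{CT99,MCM99}, and has an analogue for Julia sets \cite{HZ00}.

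We obtain no bound on the genus. Nor do we claim that the critical points in $\QF(S)$ remain local minima in the directions that break the symmetry of the cover.

\subsection{Plan of paper}
Background is collected in \S\ref{sec:prelim}. The length estimate is proved in \S\ref{sec:length}, and the locked group is constructed in \S\ref{sec:locked}. In \S\ref{sec:surface} we place a nearby group inside a surface group, and in \S\ref{sec:critical} we prove the two theorems. The appendix shows that a cusp can always be opened so as to lower the dimension.

\section{Preliminaries}\label{sec:prelim}

For a finitely generated group $G$, let $\RR(G)$ be the space of conjugacy classes of non-elementary representations into $\mathrm{PSL}(2,\CC)$. The discrete faithful ones form a closed subset $AH(G)$ \cite{JOR76}. We write $\delta(\rho)\le2$ for the critical exponent. It does not increase on passing to a subgroup, and it is lower semicontinuous on $AH(G)$ \cite{BJ97}. For a geometrically finite group of infinite covolume it is the dimension of the limit set, and it is less than $2$ \cite{SUL84}. Conversely, a Kleinian surface group with $\delta<2$ is geometrically finite \cite{BON86,CAN92}. Representations of surface groups are always assumed to be parabolic at the punctures.

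We also use Marden's stability theorem \cite{MAR74}. If a representation is close to a geometrically finite one and keeps its parabolic elements parabolic, then the two are quasiconformally conjugate with small dilatation. We use the upper half-space model, with coordinates $(x+iy,h)$.

\subsection{The bottom of the spectrum}
The bottom $\lambda_0$ of the spectrum of $\HH/G$ equals $\delta(2-\delta)$ if $\delta\ge1$, and equals $1$ otherwise \cite{SUL87}. If $G$ is geometrically finite, the spectrum below $1$ is finite \cite{LP82}. If moreover $\delta>1$, then $\lambda_0$ is a simple eigenvalue with a positive eigenfunction $\phi$. As for every positive eigenfunction on $\HH$ with eigenvalue in $[0,1]$, the first two derivatives of $\phi$ are bounded by a universal multiple of $\phi$. We call this Harnack's inequality.

For $\sum\chi_i^2=1$ and for a Lipschitz cutoff $\chi$, we have the identities
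\begin{align}
\int|du|^2&=\sum_i\int|d(\chi_iu)|^2-\sum_i\int|d\chi_i|^2u^2,\label{ims}\\
\int|d(\chi\phi)|^2&=\lambda_0\int(\chi\phi)^2+\int|d\chi|^2\phi^2.\label{agmon}
\end{align}
We also use Hardy's inequality $\int u^2h^{-3}\,dh\le\int(h\,\partial_hu)^2h^{-3}\,dh$, for $u$ vanishing at small heights.

\subsection{Opening cusps}
Let $G$ be a free, geometrically finite Kleinian group with $\delta(G)>1$. Let $c_1,\dots,c_q$ generate representatives of its maximal parabolic subgroups. For $\rho$ near the inclusion, $\rho(c_j)$ is conjugate to $\exp A_{v_j}$, where
\[
A_v=\begin{pmatrix}0&1\\ v&0\end{pmatrix}
\]
and $v_j=v_j(\rho)$ is small. Call $\rho$ \emph{allowable} if each $v_j$ either has non-negative real part or equals $-\pi^2/p^2$ for an integer $p$. In the second case $\rho(c_j)$ has order $p$.

\begin{theorem}\label{thm:open}
\begin{enumerate}
\item The map $(v_1,\dots,v_q):\RR(G)\to\CC^q$ is a holomorphic submersion at the inclusion.
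\item An allowable $\rho$ near the inclusion is the holonomy of a geometrically finite orbifold, whose cusps are the $c_j$ with $v_j=0$. If $\rho(c_j)$ is loxodromic, the cusp is replaced by an annulus of the conformal boundary, whose modulus tends to infinity as $v_j\to0$. If $\rho(c_j)$ is elliptic, it is replaced by a $2$-handle with singular cocore. As $\rho$ tends to the inclusion, $\delta(\rho)\to\delta(G)$.
\item For every non-empty $J\subset\{1,\dots,q\}$ there are allowable $\rho$, arbitrarily near the inclusion, with $\rho(c_j)$ loxodromic for $j\in J$ and parabolic for $j\notin J$, such that $\delta(\rho)<\delta(G)$.
\end{enumerate}
\end{theorem}

The proof is in the appendix.

\section{Entropy and length}\label{sec:length}

Let $F$ be an oriented surface of finite type with at least one puncture. Let $W\subset F$ be a compact $\pi_1$-injective subsurface with connected boundary $\gamma$. Given $\rho\in AH(\pi_1F)$, let $M$ be the quotient manifold and $M_W$ the cover corresponding to $\pi_1W$.

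\begin{theorem}\label{thm:length}
Let $o\in M_W$ project to a point of $M$ with injectivity radius at least $\eps$. Suppose that $\gamma$ is represented by a closed geodesic $\gamma^*\subset M_W$ of length $K$, at least two thirds of which lies in $B(o,R)$. Then
\[
K\le C(R,\eps)\sqrt{|\chi(F)|}.
\]
\end{theorem}

\begin{proof}
Let $W'$ be the closure of $F\setminus W$. Choose a pleated surface $W'\to M$ which maps the boundary to $\gamma^*$ \cite{THU}. This gives $W'$ a hyperbolic metric of finite area, with geodesic boundary of length $K$, for which the map is $1$-Lipschitz.

Consider the cut locus of $\partial W'$, as in \cite{BE88}. Its edges are dual to at most $3|\chi(F)|$ disjoint, essential, pairwise non-parallel arcs. For almost every $x\in\partial W'$, the perpendicular at $x$ first meets the cut locus inside an edge, where it meets the perpendicular from a second point $x'$. The involution $x\mapsto x'$ preserves length. Hence the set $E$ of those $x$ for which both $x$ and $x'$ map into $B(o,R)$ has measure at least $K/3$.

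Let $a$ be one of the arcs, and let $\ell$ be the length of the orthogeodesic in its class. The points $x$ belonging to $a$ lie within distance $w$ of a foot of the orthogeodesic, where $\sinh w\,\sinh(\ell/2)=1$. The geodesic from $x$ to $x'$ in the class of $a$ has length $d$ satisfying $\sinh(d/2)\le\cosh(\ell/2)$, so $d\le\ell+2$. Let $n_j$ be the number of arcs with $j\le\ell/2<j+1$ to which some point of $E$ belongs. We claim that
\begin{equation}\label{count}
n_j\le Ce^{2j}.
\end{equation}

Each disc complementary to these $n_j$ arcs is bounded by at least three arc sides, and some complementary region contains a puncture. After discarding at most two thirds of the arcs, we may therefore assume that no complementary region is a disc. The union of $W$ and the remaining arcs is then $\pi_1$-injective in $F$.

Represent each remaining arc by a geodesic from some $x\in E$ to $x'$. Lift its two halves to $M_W$, starting from $\gamma^*$. They end at two points of $B(o,R+j+2)$ which have the same image in $M$. Cover this ball by at most $Ce^{2j}$ unit balls. Form a graph with one vertex for each unit ball, and with one edge for each arc, joining balls that contain the two endpoints. The graph maps to $M$ by sending vertices to centers and edges to paths of length at most $2$.

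This map is $\pi_1$-injective on each component. Indeed, it factors through $M_W$ with one edge attached for each arc, and that space is $\pi_1$-injective in $M$. Collapsing $M_W$ to a point merely identifies the vertices of the graph, which is a $\pi_1$-injective operation.

If the ratio of edges to vertices is at least an integer $D\ge3$, the graph has a subgraph with all degrees at least $D$. With edges of length $2$, this subgraph has entropy at least $\frac12\log(D-1)$. Its entropy is at most $\delta(\rho)\le2$. So the ratio is bounded, which proves \eqref{count}.

An arc with $j\ge1$ accounts for a part of $E$ of measure at most $4w\le Ce^{-j}$. We check the same bound for $j=0$. Lift the band of points belonging to $a$ to $\HH$, and regard $a$ as an element of $\pi_1F$. For $x\in E$ on one side of the band, choose $k_x,k_x'\in\pi_1W$ with
\[
d(x,k_xo)\le R,\qquad d(x',ak'_xo)\le R.
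\]
Then $k_x^{-1}ak_x'$ moves $o$ by at most $2R+4$, so it takes boundedly many values. It determines $k_x$, because $\pi_1W*\langle a\rangle$ injects into $\pi_1F$. Each value of $k_x$ accounts for length at most $2R$. Altogether,
\[
K/3\le C\sum_{j\ge0}e^{-j}\min\{e^{2j},|\chi(F)|\}\le C\sqrt{|\chi(F)|}.\qedhere
\]
\end{proof}

To apply the theorem we need to locate the geodesics of certain long words. In a free group $G$, consider
\begin{equation}\label{word}
w_n=k_1b_1^nk_2b_2^n\cdots k_mb_m^n,
\end{equation}
where $b_i$ does not commute with $k_{i+1}b_{i+1}k_{i+1}^{-1}$ for any $i$ modulo $m$. By Baumslag's lemma \cite{BAU62}, any word of this form is non-trivial for large $n$.

\begin{lemma}\label{lem:words}
Let $\rho_n\to\rho$ in $AH(G)$, and suppose that some $\rho(b_i)$ is loxodromic. Then $\rho_n(w_n)$ is loxodromic for large $n$. For each $i$ with $\rho(b_i)$ loxodromic, its closed geodesic contains an arc which follows that of $\rho_n(b_i)$ within distance $1$ for $n-O(1)$ periods. These arcs are disjoint, and their complement has length $o(n)$.
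\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. We may thus assume that each block $\rho_n(b_i)^n$ either converges or diverges. We may also assume that the divergent blocks have limiting attracting and repelling points. These points are fixed by $\rho(b_i)$.

Let $i$ and $j$ be consecutive divergent blocks, and let $u_n$ be the subword between them, so that $\rho_n(u_n)\to u$. By Baumslag's lemma, $b_i$ and $u_nb_ju_n^{-1}$ do not commute for large $n$. Their images therefore generate a discrete free group of rank two. By \cite{JOR76}, so do $\rho(b_i)$ and $u\rho(b_j)u^{-1}$, and so these two have no common fixed point.

It follows that the broken geodesic with one segment for each divergent block has long segments and bounded Gromov products at its corners. It is therefore a uniform quasi-geodesic, and it lies at bounded distance from the axis of $\rho_n(w_n)$. If $\rho(b_i)$ is loxodromic, the corresponding segment follows a translate of the axis of $\rho_n(b_i)$. If $\rho(b_i)$ is parabolic, the segment has length $o(n)$ by subadditivity of displacement.
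\end{proof}

\section{A locked Kleinian group}\label{sec:locked}

\begin{theorem}\label{thm:locked}
For every $\eps\in(0,1)$ there are a free, geometrically finite Kleinian group $G$ of even rank, a relatively compact open neighborhood $V\subset\RR(G)$ of the inclusion, and a number $s\in(\delta(G),2)$ with the following properties.
\begin{enumerate}
\item $G=G_1*\langle g_1\rangle*\langle g_2\rangle$ is a Klein combination, where $G_1$ has connected limit set and $g_1,g_2$ are loxodromic.
\item $\delta>2-\eps$ on $\overline V\cap AH(G)$.
\item If $\rho\in\partial V\cap AH(G)$ and $\delta(\rho)\le s$, then $\rho$ sends some parabolic element of $G$ to a loxodromic one.
\end{enumerate}
\end{theorem}

We call a representation \emph{pared} if it keeps all parabolic elements parabolic. The construction has three steps. We first lock $g_1$ and $g_2$ against a piece of the hexagonal circle packing. We then show that every pared deformation of the packing shortens some cusp. Finally we attach weights, so that shortening a cusp raises the dimension.

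\subsection{Interlocking}
There is a smooth Jordan domain $U$ such that every non-zero M\"obius vector field points strictly outward at some point of $\partial U$. To see this, fix three points, and let $\partial U$ contain all but a short arc of a tiny circle around each of them. A field of norm one is bounded below at one of the three points. It is then nearly constant on the corresponding circle.

Choose Jordan domains $U_1^\pm,U_2^\pm$ with disjoint closures and with $\infty\in U_1^+$. Take each $U_i^+$ to be a M\"obius image of $U$, and each $U_i^-$ to be a M\"obius image of its exterior. Let $g_i$ map the exterior of $U_i^-$ onto $U_i^+$, and let $\mathcal D$ be the complement of the four closures.

Let $\mathcal N\subset\mathrm{PSL}(2,\CC)$ be the exponential of a small closed ball. Every $k\in\partial\mathcal N$ moves some point of $\partial U_i^+$ to the outside, so $kg_i\mathcal D$ meets $\mathcal D$. By compactness there is a compact connected $\mathcal D_0\subset\mathcal D$ such that all the sets $kg_i\mathcal D_0\cap\mathcal D_0$ contain discs of a fixed radius.

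Take a fine equilateral triangulation of the plane, and group its triangles into a honeycomb of regular hexagons with sides of two edges. Let $\mathcal B$ be the union of the hexagons meeting $\mathcal D_0$. An edge of $\mathcal B$ is \emph{interior} if it lies in two triangles of $\mathcal B$. Every interior edge has an interior endpoint, and any two triangles are connected by a chain crossing interior edges.

Center congruent discs at the vertices of $\mathcal B$, tangent along the edges. Let $G_1^0$ be the orientation-preserving subgroup of the group generated by reflections in their boundaries. It is generated by thrice-punctured sphere groups $G_t$, one for each triangle $t$, and the limit set of $G_t$ is the incircle of $t$. Each edge $e$ gives a parabolic element $c_e$. By Klein combination \cite{MAS88},
\[
G^0=G_1^0*\langle g_1\rangle*\langle g_2\rangle
\]
is free and geometrically finite.

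\begin{lemma}\label{lem:hook}
If the triangulation is fine enough, no discrete faithful representation $\rho$ of $G^0$ is the identity on $G_1^0$ and has $\rho(g_i)g_i^{-1}\in\partial\mathcal N$ for some $i$.
\end{lemma}

\begin{proof}
The incircles form a connected net, whose holes near $\mathcal D_0$ are small. The image of this net under $\rho(g_i)$ is connected, is not small, and passes near the center of a disc of fixed radius in $\mathcal D_0$. So it meets the net.

Thus the geometrically finite subgroups $G_1^0$ and $\rho(g_i)G_1^0\rho(g_i)^{-1}$ intersect trivially but have a common limit point. By Susskind--Swarup \cite{SS92}, such a point has a stabilizer of rank two. This is impossible in a free group.
\end{proof}

Let $V^0\subset\RR(G^0)$ consist of the representations whose restriction to $G_1^0$ lies in a small open ball of a slice to conjugation through the inclusion, and for which both $\rho(g_i)g_i^{-1}$ lie in the interior of $\mathcal N$.

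\subsection{Cross ratios}\label{sec:cross}
For an oriented interior edge $e$, choose the M\"obius coordinate in which its two circles are the lines $y=0$ and $y=1$, taken in that order. Let $\mathsf D(a)$ be the disc with diameter $[a,a+i]$. We normalize so that the third discs of the two adjacent triangles $t,t'$ are $\mathsf D(0)$ and $\mathsf D(\sqrt3)$. Then $c_e(z)=z+2i$. Reversing $e$ changes the coordinate by the half-turn $\iota(z)=\sqrt3+i-z$.

Let $\rho\in\overline{V^0}$ be pared. Since $G_t$ is rigid, $\rho$ is given on $G_t$ by conjugation with a unique $k_t$ near the identity. The element $k_t^{-1}k_{t'}$ commutes with $c_e$. In the coordinate of $e$ it is therefore a translation by some $z_e\in\CC$, which does not depend on the orientation. We take the slice so small that $|z_e|\le1/2$.

\begin{lemma}\label{lem:flower}
There is $\eps_0>0$ such that every pared $\rho\in\partial V^0\cap AH(G^0)$ has $\Re z_e\le-\eps_0$ for some interior edge $e$.
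\end{lemma}

\begin{proof}
By compactness, it is enough to rule out that $\Re z_e\ge0$ for all $e$. Number the edges at an interior vertex cyclically, and put $D_j=\sqrt3+z_{e_j}$. The change from the deformed coordinate of $e_j$ to that of $e_{j+1}$ is $z\mapsto1/(D_j-z)$. The product of the six changes is the identity. Hence every solution of
\[
x_{j+1}+x_{j-1}=D_jx_j
\]
satisfies $x_{j+6}=-x_j$. The sign is found by continuity from the case $D_j=\sqrt3$.

On such sequences, the left side is a self-adjoint operator with largest eigenvalue $2\cos(\pi/6)=\sqrt3$. Therefore
\[
\sum_{j=1}^6\Re D_j\,|x_j|^2\le\sqrt3\sum_{j=1}^6|x_j|^2,
\]
with equality only if $x_{j+1}+x_{j-1}=\sqrt3x_j$. If all $\Re D_j\ge\sqrt3$, equality holds for every solution, and so all $D_j=\sqrt3$.

Thus every $z_e$ vanishes and all the $k_t$ agree. The restriction of $\rho$ to $G_1^0$ is then the center of the slice, which contradicts Lemma \ref{lem:hook}.
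\end{proof}

\subsection{Chains and weights}
Fix a large integer $n$. For each oriented interior edge, add the discs $\mathsf D(-1),\dots,\mathsf D(-n)$ to the packing. The disc $\mathsf D(-1)$ is inscribed in the interstice of $t$, and is shared by the edges of $t$. The remaining discs run toward the point of tangency corresponding to $e$. Include the reflections in the new circles, and pass again to the orientation-preserving subgroup.

The plane $x=-n$ covers a totally geodesic thrice-punctured sphere, which bounds a funnel. We replace this funnel by a \emph{weight}, defined as follows. Let $\Delta$ be a maximally cusped four-punctured sphere group. Such groups accumulate on degenerate groups \cite{MIN99}, so by lower semicontinuity $\delta(\Delta)$ can be taken as close to $2$ as we like. The weight is $\HH/\Delta$ with one of its four funnels removed. We glue it in the same way for every oriented edge.

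The glued subgroup is a free factor of $\Delta$. So we obtain a free, geometrically finite group $G_1\supset G_1^0$. Its limit set is connected, since $G_1$ is generated by Fuchsian lattices which are linked by common parabolic elements. Put
\[
G=G_1*\langle g_1\rangle*\langle g_2\rangle,\qquad M=\HH/G.
\]
The parity of the rank does not depend on $n$. If it is odd, we inscribe one more disc in an unused triangular interstice next to a boundary edge.

The handles $g_i$ do not disturb this picture. They are attached by removing the sets where some $U_i^\pm$ has visual measure greater than $1/2$. These sets avoid the half-spaces over the discs, the half-spaces over the incircles, and a neighborhood of each point of tangency.

Cut $M$ along the planes $x=-1,\dots,-n$ of all the oriented interior edges. This gives one central block, the weights, and copies of a single chain block. The central block and the chain block do not depend on $n$ or $\Delta$. Their doubles are geometrically finite of infinite volume. Hence there is $\lambda_1\in(0,1]$, independent of $n$ and $\Delta$, with
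\begin{equation}\label{light}
\int_B|du|^2\ge\lambda_1\int_Bu^2
\end{equation}
for each such block $B$ and all $u\in H^1(B)$. We now fix $\Delta$ with $\delta(\Delta)>2-\eps$ and $\lambda_0(\Delta)\le\lambda_1/6$. Then
\[
\lambda:=\lambda_0(M)\le\lambda_1/6.
\]

In the coordinate of $e$, put $r=\sqrt{(x-\sqrt3/2)^2+h^2}$. For a large constant $R_0$, let $Z_e\subset M$ be the region $r\ge R_0$, together with the two weights of $e$. These regions are disjoint, are isometric to one another, and are invariant under $\iota$. Extend $r$ to $M$ by setting it equal to $R_0$ outside the $Z_e$ and to $n$ on the weights, and truncate it at $n$. Then $|dr|\le h$ in $Z_e$. Each $Z_e$ contains the \emph{slab}
\[
P_e=\{1/2\le x\le\sqrt3-1/2,\ r\ge R_0\}/\langle c_e\rangle.
\]
Normalize the positive eigenfunction $\phi$ of $M$ by $\sum_e\int_{P_e}\phi^2=1$, and put
\[
m(t)=\int_{r\le t}\phi^2.
\]

\begin{lemma}\label{lem:mass}
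For each fixed $t$, we have $m(t)\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
All constants are independent of $n$. The double of a weight $B$ has no essential spectrum below $1$. So there is a compact $K\subset B$ with
\[
\int_Bu^2\le2\int_B|du|^2+C\int_Ku^2.
\]
Combining this with \eqref{light} and $\lambda\le\lambda_1/6$, we bound $\int_M\phi^2$ by a constant times the integral of $\phi^2$ over the copies of $K$. These lie within distance $2\log n+O(1)$ of the bottom of a slab. Harnack's inequality gives $\int_M\phi^2\le Cn^{p-1}$ for some $p\ge2$.

Let $t\le n/2$ be large. Apply \eqref{agmon} and \eqref{light} with a cutoff which falls from $1$ at $r=t$ to $0$ at $r=2t$. For any $\eta>0$ we obtain
\[
(\lambda_1-\lambda)m(t)\le\int_{t\le r\le2t}(h/t)^2\phi^2\le\eta^2m(2t)+4\int_{t\le r\le2t,\ h\ge\eta t}\phi^2.
\]
The last region has volume $O_\eta(t^{-1})$. It lies within distance $O_\eta(1)$ of the parts of the slabs at heights between $t$ and $2t$, whose volume is comparable to $t^{-2}$. By Harnack's inequality, the last integral is $O_\eta(t)$. Choosing $\eta$ small gives $m(t)\le2^{-p}m(2t)+Ct$. Iterating up to $n/2$, we find
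\begin{equation}\label{linear}
\limsup_{n\to\infty}m(t)\le Ct.
\end{equation}

Next let $u$ be supported in $\{r\le n/2\}$. Choose a cutoff $\theta(h)$ which vanishes for $h\le R_0$ and equals $1$ for $h\ge h_1$. For $h_1$ large, its gradient can be made as small as we like. By Hardy's inequality and \eqref{light},
\[
\int_{h\ge h_1}u^2\le\int|d(\theta u)|^2\le\frac54\int|du|^2.
\]
If $R_1>R_0$ satisfies $h_1^2/R_1^2\le\lambda_1/4$, it follows that
\[
\int_{r\ge R_1}(h/r)^2u^2\le\frac32\int|du|^2.
\]
Take $u=\chi\phi$, where $\chi$ is $\min\{1,(r/R_1)^{-2/3}\}$ cut off between $r=t$ and $r=2t$. By \eqref{agmon},
\[
\int|du|^2\le\Big(\frac16+\frac49\cdot\frac32\Big)\int|du|^2+C(R_1)\,t^{-4/3}m(2t).
\]
With \eqref{light} and \eqref{linear}, this gives $\limsup_n m(R_1)\le C(R_1)t^{-1/3}$. Now let $t\to\infty$.
\end{proof}

The region $Z_e$ also embeds in the quotient $M(0)$ of $\HH$ by a subgroup of $G$. This subgroup is built from the two lines of $e$, the discs $\mathsf D(-j)$ and $\mathsf D(\sqrt3+j)$ for $0\le j\le n$, and the two weights. Conjugating its right half by a translation $z$, with $|z|\le1/2$, gives a manifold $M(z)$. It is obtained from $M(0)$ by stretching and shearing the region $1/2\le x\le\sqrt3-1/2$ affinely.

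\begin{lemma}\label{lem:short}
For $n$ large, $\lambda_0(M(z))<\lambda$ whenever $|z|\le1/2$ and $\Re z\le-\eps_0$.
\end{lemma}

\begin{proof}
Choose $e$ with $\int_{P_e}\phi^2$ bounded below independently of $n$. On $Z_e$, put $\psi=\phi+\phi\circ\iota$ and $f=\chi\psi$, where $\chi$ rises from $0$ at $r=R_0$ to $1$ at $r=2R_0$. By \eqref{agmon} and Lemma \ref{lem:mass},
\[
\int_{M(0)}|df|^2-\lambda f^2\longrightarrow0,
\]
while $\int_{P_e}f^2\ge c>0$.

The horizontal derivative of $\psi$ vanishes on the axis of $\iota$. The horizontal sections of $P_e$ have diameter $O(1/h)$. So the horizontal derivative is $O(\psi/h)$ on $P_e$. By Lemma \ref{lem:mass}, the horizontal part of $\int_{P_e}|df|^2$ tends to zero.

Transplant $f$ to $M(z)$. The affine map preserves heights and has Jacobian $1+\Re z/(\sqrt3-1)$. Therefore
\[
\int_{M(z)}|df|^2-\lambda f^2=\frac{\Re z}{\sqrt3-1}\int_{P_e}\big((h\,\partial_hf)^2-\lambda f^2\big)+o(1),
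\]
uniformly in $z$. By Hardy's inequality the last integral is at least $(1-\lambda)c$. So the left side is negative for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:locked}]
Fix $n$ as in Lemma \ref{lem:short}. For each triangle $t$, let $\widehat G_t\supset G_t$ be the subgroup built from the three discs of $t$ and from the discs and weights added in its interstice. Its conformal boundary consists of thrice-punctured spheres. By Marden's theorem, the inclusion is isolated among its pared representations.

Choose a small ball about the inclusion in $\RR(\widehat G_t)$. We require that its closure contain no other pared representation, and that $\delta>2-\eps$ at the discrete faithful points of the closure. Let $V$ consist of the representations of $G$ whose restrictions lie in $V^0$ and in these balls. These subgroups generate $G$, and $\widehat G_t\cap G^0$ is non-elementary, so $\overline V$ is compact. Properties (1) and (2) hold.

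A pared $\rho\in\partial V\cap AH(G)$ is a conjugation on each $\widehat G_t$, so its restriction to $G^0$ lies in $\partial V^0$. By Lemma \ref{lem:flower}, its manifold is covered by some $M(z_e)$ with $\Re z_e\le-\eps_0$. By Lemma \ref{lem:short}, $\delta(\rho)>\delta(G)$. These $\rho$ form a compact set and $\delta$ is lower semicontinuous. So $s$ can be chosen to satisfy (3).
\end{proof}

\section{From free groups to surface groups}\label{sec:surface}

Fix $G$, $V$ and $s$ as in Theorem \ref{thm:locked}. The manifold $\HH/G$ is the interior of a handlebody $H$ of even genus. We may write $H\cong W\times I$, where $W$ has connected boundary. There are many such product structures, and each one identifies $G$ with $\pi_1W$.

\begin{definition}
Given a product structure and a number $A$, a pair $(F,\rho)$ is \emph{admissible} if $F\supset W$ is a surface as in \S\ref{sec:length}, $|\chi(F)|\le A$, and $\rho\in AH(\pi_1F)$ satisfies $\rho|_G\in\overline V$ and $\delta(\rho)\le s$.
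\end{definition}

\begin{theorem}\label{thm:barrier}
There are a product structure and a number $A$ such that some admissible pair has $\delta(\rho)<s$, and every admissible pair has $\rho|_G\in V$.
\end{theorem}

\subsection{A family of product structures}
The handlebody $H$ is obtained from the handlebody $H_1$ of $G_1$ by attaching two $1$-handles. Let $m_1,m_2$ be their meridians. The cusps form a multicurve $\mathbf c\subset\partial H_1$ which is disjoint from the handles. Since $G_1$ has connected limit set, each component of $\partial H_1\setminus\mathbf c$ is $\pi_1$-injective.

Choose a simple arc in $\partial H_1$ which joins the feet of the first handle, crosses every component of $\mathbf c$, and forms no bigon with $\mathbf c$. A long subarc of a curve close to a filling lamination will do. We may assume that the arc avoids the feet of the second handle. Close it up over the first handle to obtain a curve $\alpha_0$. Let $\alpha_0'$ be a band sum of $\alpha_0$ with $m_2$, along an arc disjoint from $m_1$ and $\mathbf c$.

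Let $T$ be the product of the Dehn twists about $\mathbf c$. Put
\[
\alpha_N=T^N\alpha_0,\qquad\alpha_N'=T^N\alpha_0'.
\]
As an element of $G$, the curve $\alpha_N$ has the form \eqref{word} with exponent $N$. The $b_i$ are generators of the parabolic subgroups, and every cusp occurs. The non-commutation condition holds because the arcs of $\alpha_0\setminus\mathbf c$ are essential in $\pi_1$-injective pieces, except for one arc, which crosses the first handle.

The curves $\alpha_0$ and $\alpha_0'$ bound an annulus in $H$. Twisting along it slides a foot of the second handle around $\alpha_0$. This homeomorphism $\Psi$ of $H$ acts on $\partial H$ by opposite Dehn twists about $\alpha_0$ and $\alpha_0'$. In a suitable basis $a,b,\alpha_0,b',\dots$ of $G$, it sends $a$ to $\alpha_0a$ and fixes the other elements.

Every automorphism of $G$ is induced by a homeomorphism of $H$. So there is a product structure whose curve $\gamma_0=\partial W\times\{1/2\}$ represents $[a,b][\alpha_0,b']\cdots$. Then $\Psi^k\gamma_0$ represents
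\[
\alpha_0^k\,u\,\alpha_0^{-k}\,u',
\]
where $u$ and $u'$ are fixed and do not commute with $\alpha_0$.

There is also a homeomorphism $\Theta_N$ of $H$ which takes $\alpha_0,\alpha_0'$ to $\alpha_N,\alpha_N'$. Indeed, the feet of the handles and the two chosen arcs have a neighborhood in $\partial H_1$ consisting of two discs. The restriction of $T^N$ to these discs extends to a homeomorphism of $\partial H_1$ isotopic to the identity. This extends over $H_1$, and then over the handles.

We use the product structures with boundary curves
\[
\gamma_{N,k}=\Theta_N\Psi^k\gamma_0.
\]
Each is obtained from $\Theta_N\gamma_0$ by $k$ opposite twists about $\alpha_N$ and $\alpha_N'$. The curve $\Theta_N\gamma_0$ meets each of these in at most $\beta$ points, where $\beta$ does not depend on $N$.

\begin{proposition}\label{prop:lower}
There is $c>0$ with the following property. Let $N$ be large, and let $k$ be large in terms of $N$. If $F\supset W$ for the product structure $\gamma_{N,k}$, and if $\rho\in AH(\pi_1F)$ has $\rho|_G\in\partial V$ and $\delta(\rho)\le s$, then $|\chi(F)|\ge ck^2N^2$.
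\end{proposition}

\begin{proof}
The set $\mathcal C=\{\sigma\in\partial V\cap AH(G):\delta(\sigma)\le s\}$ is compact. Choose a compact set of representatives and a base point $o\in\HH$. By Theorem \ref{thm:locked}, each $\sigma\in\mathcal C$ makes some cusp loxodromic.

Lemma \ref{lem:words} and compactness give constants $c_1$ and $R$ such that the following holds for all large $N$ and all $\sigma\in\mathcal C$. The geodesic of $\alpha_N$ has length at least $c_1N$, and three quarters of it lies in $B(o,R)$.

Fix $N$, and apply the lemma again, with exponent $k$, to $\gamma_{N,k}$. For large $k$ and all $\sigma\in\mathcal C$, its geodesic has length at least $c_1kN$, and two thirds of it lies in $B(o,R+1)$.

Two non-commuting elements of $G$ have bounded displacement at $o$. By the Margulis lemma, the injectivity radius at $o$ is bounded below for every torsion-free discrete group containing $\sigma(G)$. Now apply Theorem \ref{thm:length}.
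\end{proof}

\subsection{Necklaces}
We write $\Ext_X$ for extremal length on a Riemann surface $X$.

\begin{proposition}\label{prop:upper}
For every $\eta>0$ there is $C$ with the following property. Let $\sigma$ be a convex cocompact structure on $H$ with conformal boundary $X$, and fix $N$. For large $k$ there are $F\supset W$, for the product structure $\gamma_{N,k}$, and $\rho\in\QF(F)$ with $\rho|_G=\sigma$, such that
\[
\lambda_0(\rho)\ge\lambda_0(\sigma)-\eta,\qquad|\chi(F)|\le Ck^2\Ext_X(\alpha_N+\alpha_N').
\]
\end{proposition}

\begin{proof}
By \cite{STR84}, $\alpha_N$ and $\alpha_N'$ are the cores of disjoint annuli whose reciprocal moduli add up to $\Ext_X(\alpha_N+\alpha_N')$. Shrink them to disjoint closed annuli of modulus $\mu$, where
\[
1/\mu=2\Ext_X(\alpha_N+\alpha_N').
\]
Choose a smooth conformal metric on $X$ in which each is a flat cylinder of circumference $1$ and height $\mu$.

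Arrange that $\Theta_N\gamma_0$ crosses each cylinder in equally spaced vertical segments. Rotate the circle at height $t$ by $\pm kf(t)$. Here $f$ increases smoothly from $0$ to $1$, is constant near the ends, and has $f'\le2/\mu$. The resulting curve represents $\gamma_{N,k}$ and has length at most $2\beta k+O(1)$. For large $k$, neighboring strands are at least $\mu/(4\beta k)$ apart. The curvature is $O(\sqrt k)$, because $(f'')^2=O(f')$.

Let $d=\tau\mu/k$, where $\tau$ is a small constant to be chosen. Place along the curve a closed chain of an even number of tangent round discs, of diameter $(1+o(1))d$. To do so, center every second disc on the curve, and insert a tangent disc in each gap. The number of discs is at most $3\beta k^2/(\tau\mu)$ for large $k$. At scale $d$, the chain converges uniformly to a straight chain of equal discs.

Remove from $\HH/\sigma(G)$ the half-spaces over these discs, and double along the resulting boundary planes. We obtain a geometrically finite manifold $M$, whose cusps come from the tangencies. As a pared manifold it is $F\times I$, where $F$ is the double of the interior of $W$ along one open boundary arc for each disc. So its holonomy $\rho$ is quasi-Fuchsian and restricts to $\sigma$. Moreover $|\chi(F)|$ is $2|\chi(W)|$ plus the number of discs.

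It remains to estimate $\lambda_0(M)$ using \eqref{ims}. Fix $R$ large in terms of $\eta$. Take $\chi_0^2+\chi_1^2=1$, with gradients $O(1/R)$, where $\chi_0$ vanishes on the planes and $\chi_1$ vanishes at distance $R$ from them. On each half of $M$, the function $\chi_0u$ extends by zero to $\HH/\sigma(G)$. So its Rayleigh quotient is at least $\lambda_0(\sigma)$.

Choose $\tau$ small in terms of $R$ and $\beta$. Then the planes within distance $R+1$ of any point belong to a bounded run of consecutive discs. Average their cyclic indices, with weights $(R+1-\mathrm{dist})_+$. This gives a circle-valued function on the support of $\chi_1$, with Lipschitz constant depending only on $R$. Using it, we split $\chi_1^2$ into squares of cutoffs with total error at most $\eta/4$ in \eqref{ims}. Each new cutoff is supported near a run of at most $L$ discs, where $L=L(R,\eta)$.

Each of the resulting functions lifts to the manifold obtained by doubling $\HH$ along the planes of that finite run alone. As $k\to\infty$, these runs converge to straight chains, whose groups are Fuchsian and have $\lambda_0=1$. By Marden's theorem, the Rayleigh quotients are at least $1-o(1)$. Hence $\lambda_0(M)\ge\lambda_0(\sigma)-\eta$ for large $k$.
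\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
Choose $\eta>0$ with $\lambda_0(G)>s(2-s)+2\eta$. Let $c$ and $C$ be the constants of Propositions \ref{prop:lower} and \ref{prop:upper}.

The measured laminations $(\alpha_N+\alpha_N')/N$ converge to a weighted multicurve $\mathbf c'$ supported on $\mathbf c$. Use Theorem \ref{thm:open} to open all the cusps of $G$ by a small positive amount. This gives a convex cocompact $\sigma\in V$ with
\[
\lambda_0(\sigma)>s(2-s)+\eta,\qquad\Ext_X(\mathbf c')<c/(2C).
\]
Extremal length is continuous on measured laminations \cite{KER80}. So for large $N$,
\[
\Ext_X(\alpha_N+\alpha_N')<cN^2/(2C).
\]
Fix such an $N$, take $k$ large, and put $A=ck^2N^2/2$. Proposition \ref{prop:upper} provides an admissible pair with $\delta<s$. Proposition \ref{prop:lower} shows that no admissible pair has $\rho|_G\in\partial V$.
\end{proof}

\section{Critical points}\label{sec:critical}

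Fix the product structure and the number $A$ from Theorem \ref{thm:barrier}. Let $\delta_*$ be the infimum of $\delta$ over all admissible pairs. Then $2-\eps\le\delta_*<s$. There are only finitely many topological types of pairs $F\supset W$ to consider. Let $\mathrm{Mod}_W$ be the group of mapping classes of $F$ which are the identity on $W$.

\begin{lemma}\label{lem:limit}
Let $(F,\rho_n)$ be admissible. Pass to a suitable subsequence and change the $\rho_n$ by elements of $\mathrm{Mod}_W$. Then there is an essential subsurface $F'\supset W$ on which the $\rho_n$ converge to an admissible pair $(F',\rho)$, with $\delta(\rho)\le\liminf\delta(\rho_n)$.
\end{lemma}

\begin{proof}
We may assume that $\rho_n|_G$ converges. If $\gamma=\partial W$ is parabolic in the limit, take $F'$ to be the interior of $W$.

Otherwise, choose pleated surfaces for $W'=\overline{F\setminus W}$ as in \S\ref{sec:length}. Their boundary lengths converge to a positive number. By Deligne--Mumford compactness, we may change markings and pass to a subsequence so that a fixed multicurve has length tending to zero, and the metrics converge on its complement. Let $W''$ be the complementary piece containing $\gamma$.

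Generators of $\pi_1W''$ have bounded displacement at some point of the axis of $\rho_n(\gamma)$. After Dehn twisting about $\gamma$, we may take this point in a bounded set. So a subsequence converges on $F'=W\cup W''$. The limit is discrete and faithful, and it is parabolic at the punctures of $F'$. Lower semicontinuity gives the rest.
\end{proof}

By the lemma, $\delta_*$ is attained. Among the surfaces on which it is attained, fix one, $F$, with the fewest curves in a pants decomposition. Let $\mathcal M$ be the set of admissible $\rho$ on $F$ with $\delta(\rho)=\delta_*$.

\begin{theorem}\label{thm:min}
The set $\mathcal M$ is compact modulo $\mathrm{Mod}_W$. Each of its points is quasi-Fuchsian and is a local minimum of $\delta$ on $\QF(F)$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:limit} to a sequence in $\mathcal M$. The choice of $F$ forces $F'=F$, which gives compactness.

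Let $\rho\in\mathcal M$. Since $\delta_*<2$, it is geometrically finite. By Theorem \ref{thm:barrier}, $\rho|_G$ lies in the open set $V$. If $\rho$ had accidental parabolics, Theorem \ref{thm:open}(3) would open them and produce an admissible pair with $\delta<\delta_*$. So $\rho$ is quasi-Fuchsian. Every nearby point of $\QF(F)$ with $\delta\le s$ is admissible, so $\rho$ is a local minimum.
\end{proof}

Let $F_p$ be the closed orbifold obtained by replacing the punctures of $F$ with cone points of order $p$.

\begin{theorem}\label{thm:orb}
For all large $p$, the function $\delta$ has a local minimum $\rho_p$ on $\QF(F_p)$, and $\delta(\rho_p)\to\delta_*$.
\end{theorem}

\begin{proof}
Choose a compact set $\mathcal K\subset\mathcal M$ which meets every orbit of $\mathrm{Mod}_W$. Choose a compact neighborhood $\mathcal K'$ of $\mathcal K$ in $\RR(\pi_1F)$. We take it so small that those of its points which are parabolic at the punctures are quasi-Fuchsian and restrict to $V$.

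Let $\mathcal K_p\subset\mathcal K'$ be the compact subset on which $v_j=-\pi^2/p^2$ at every puncture. By Theorem \ref{thm:open}, for large $p$ it consists of convex cocompact representations of $\pi_1F_p$. By the same theorem, every point of $\mathcal K$ is a limit of points of $\mathcal K_p$, and $\delta$ is continuous along convergent sequences.

Let $\rho_p'$ minimize $\delta$ on $\mathcal K_p$. Then $\delta(\rho_p')\to\delta_*$, and every accumulation point $\rho$ of the $\rho_p'$ lies in $\mathcal M$. Some element of $\mathrm{Mod}_W$ moves $\rho$ into $\mathcal K$. It moves the nearby $\rho_p'$ into the interior of $\mathcal K'$ without changing $\delta$. Hence for all large $p$ the minimum on $\mathcal K_p$ is attained at an interior point.
\end{proof}

Since $\delta_*$ is attained, Theorem \ref{thm:locked}(2) gives $\delta_*>2-\eps$. This proves the second theorem of the introduction. The first follows from it.

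\begin{theorem}
Let $p$ be large, and let $S\to F_p$ be a finite regular cover by a closed surface. The restriction $\rho$ of $\rho_p$ to $\pi_1S$ is a critical point of $\delta$ on $\QF(S)$, with $\delta(\rho)>2-\eps$.
\end{theorem}

\begin{proof}
Such covers exist by Selberg's lemma, and passing to a subgroup of finite index does not change the limit set. The deck group acts on $\QF(S)$, preserves $\delta$, and fixes $\rho$. Its invariant tangent vectors at $\rho$ are those tangent to $\QF(F_p)$, and $d\delta$ vanishes on them by Theorem \ref{thm:orb}. Since $d\delta$ is invariant, its value on any vector equals its value on the average of that vector over the deck group. So $d\delta=0$ at $\rho$.
\end{proof}

\textbf{Remark:} Theorem \ref{thm:barrier} also shows that the sublevel set $\{\delta<s\}\subset\QF(F)$ is disconnected. Its part with $\rho|_G\in V$ is non-empty, open and closed in it, and contains no Fuchsian group.

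\section{Appendix}

We prove Theorem \ref{thm:open}. Put $M=\HH/G$, $\delta=\delta(G)$ and $\lambda=\delta(2-\delta)$.

\subsection{Gluing}
The kernel of $(dv_1,\dots,dv_q)$ is the parabolic cohomology of $G$. For a geometrically finite group, this is the tangent space to the quasiconformal deformation space \cite[Theorem 8.44]{KAP01}, which has codimension $q$. This proves (1).

Normalize a cusp so that $c(z)=z+1$, and put $r=\sqrt{y^2+h^2}$. For $R$ large, the regions $\{r\ge R\}/\langle c\rangle$ embed disjointly in the Kleinian manifold of $G$, and the limit set lies in $|y|<R-1$. For $R'\ge R$, let $\overline M(R')$ be the complement of the regions $r>R'$. It is compact, and it includes part of the conformal boundary.

Let $Y_v$ be the quotient of $\HH$ by $\langle\exp A_v\rangle$. Its spectrum is contained in $[1,\infty)$. Define
\[
\Phi_v(x+iy,h)=\exp(xA_v)\cdot(iy,h).
\]
For fixed $R'$ and small allowable $v$, this map embeds $\{r\le R'\}/\langle c\rangle$ in the Kleinian orbifold of $Y_v$. Indeed, $\Phi_v$ is close to the identity for bounded $x$. On the other hand, the entry $\sinh(x\sqrt v)/\sqrt v$ of $\exp(xA_v)$ is large when $x$ is large, where $x$ is taken modulo $p$ in the elliptic case. Then $\exp(xA_v)$ moves the half-disc $\{x=0,\ r\le R'\}$ off itself.

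In the loxodromic case, the conformal boundary of $Y_v$ is the torus $\CC/(\ZZ+\ZZ\pi i/\sqrt v)$. The complement of the image is a solid torus, which meets it in an annulus of modulus tending to infinity. In the elliptic case the complement is a $2$-handle with singular cocore.

For $\rho$ near the inclusion, choose $\rho$-equivariant maps from the universal cover of $\overline M(2R)$ to $\overline{\HH}$. We take them smooth up to the conformal boundary and smooth in $\rho$, and equal to $\Phi_{v_j}$, up to the normalizing isometry, on the collars $R\le r\le2R$. Such maps are obtained by a partition of unity, as in the Ehresmann--Thurston principle \cite{THU}. The pulled back metrics depend smoothly on $\rho$, in the supremum norm defined by the metric of $M$. Attaching the outer parts of the $Y_{v_j}$ gives a complete orbifold $M_\rho$ with holonomy $\rho$, as described in (2).

For any $R'$, the orbifold $M_\rho$ contains an almost isometric copy of $\overline M(R')$ once $\rho$ is close enough to the inclusion. Transplanting functions gives $\limsup\lambda_0(M_\rho)\le\lambda$. Conversely, apply \eqref{ims} with two cutoffs which change between $r=R$ and $r=R'$ and have gradients $O(1/\log R')$. One of the two functions lives on $M$ and the other on the $Y_{v_j}$. The min-max principle then shows that $\lambda_0(M_\rho)\to\lambda$, and that the rest of the spectrum stays a definite distance above $\lambda$. This proves (2).

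\subsection{Lowering the dimension}
By (1), there is a holomorphic family $\rho_v$ with $v_j=v$ for $j\in J$ and $v_j=0$ otherwise. We show that one of the two choices $v=\pm i\eps$ lowers the dimension when $\eps$ is small.

The eigenfunction of $M$ is the Poisson integral of the Patterson--Sullivan measure $\nu$, which has no atoms \cite{SUL84}. In the coordinate of a cusp, put $D=\Lambda\cap\{0\le x<1\}$, where $\Lambda$ is the limit set. Define
\[
\psi_v=\sum_{k\in\ZZ}\int_DP\big(\exp(kA_v)\,\cdot\,,\xi\big)^\delta\,d\nu(\xi),\qquad P((z,h),\xi)=\frac h{|z-\xi|^2+h^2}.
\]
Then $\psi_0=\phi$. On the outer part of $Y_v$, the function $\psi_v$ lies in $H^1$ and solves $\Delta\psi_v+\lambda\psi_v=0$.

\begin{lemma}\label{lem:expand}
For $v=\pm i\eps$, on the collar $R\le r\le2R$,
\[
w:=\psi_v\circ\Phi_v-\phi=h^\delta\big(\pm\eps\,b+\kappa\,\nu(D)\,\eps^{\delta-1/2}+O(\eps^\delta)\big).
\]
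Here $b$ is a fixed function with bounded Euclidean $C^1$ norm, the error is measured in the same norm, and $\kappa<0$ depends only on $\delta$.
\end{lemma}

\begin{proof}
Put $t=x+k$, $S=\sinh(t\sqrt v)/\sqrt v$ and $\zeta=\sqrt v\coth(t\sqrt v)$. Finitely many terms of the sum depend smoothly on $v$, so we may assume that $|t|$ is large. The $k$-th integrand of $\psi_v\circ\Phi_v$ is $h^\delta|S|^{-2\delta}E(\zeta,v)$, where
\[
E(\zeta,v)=\big(|1+\zeta(iy-\xi)-iyv\xi|^2+h^2|\zeta-v\xi|^2\big)^{-\delta}.
\]
This function is smooth near the origin, and $E(0,0)=1$. Since $v$ is imaginary,
\[
|S|^{-2\delta}-|t|^{-2\delta}=\eps^\delta\,\Upsilon(t\sqrt\eps),\qquad
\Upsilon(t)=\Big(\sinh^2\tfrac t{\sqrt2}+\sin^2\tfrac t{\sqrt2}\Big)^{-\delta}-|t|^{-2\delta}.
\]
The function $\Upsilon$ is negative, because $\sinh^2a+\sin^2a>2a^2$ for $a\ne0$. It is $O(|t|^{4-2\delta})$ near zero, it is integrable, and it has bounded variation. So these terms sum to $\kappa\eps^{\delta-1/2}+O(\eps^\delta)$, where $\kappa=\int\Upsilon<0$.

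It remains to sum $|S|^{-2\delta}(E-1)$. For $|t|\le\eps^{-1/2}$ we have
\[
|S|^{-2\delta}=|t|^{-2\delta}(1+O(\eps^2t^4)),\qquad\zeta=t^{-1}+vt/3+O(\eps^2|t|^3).
\]
So this term differs from its value at $v=0$ by $\pm\eps b_k+O(\eps^2|t|^{3-2\delta})$. Here $b_k$ is independent of $\eps$, and $b_k=O(|t|^{1-2\delta})$ is summable because $\delta>1$. The errors sum to $O(\eps^\delta)$.

For $|t|\ge\eps^{-1/2}$, the term and its value at $v=0$ are both $O(\sqrt\eps\,|t|^{-2\delta})$. These terms, and the tail of $\eps\sum b_k$, also sum to $O(\eps^\delta)$. Differentiating once in $x$, $y$ or $h$ does not worsen any of the error bounds. Integrating over $D$ completes the proof.
\end{proof}

Let $Q_v(f,u)=\int\langle df,du\rangle-\lambda fu$ on $M_{\rho_v}$. Choose two cutoffs in each collar with $j\in J$. The first, $\chi$, rises from $0$ to $1$ between $r=R$ and $r=4R/3$. The second, $\theta$, falls from $1$ to $0$ between $r=5R/3$ and $r=2R$. Extend both by constants. On the cusps which are not opened, the metric is unchanged; there and in their collars we take $\chi=0$ and $\theta=1$.

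Define $f=\phi+\chi w$ inside and $f=\psi_v$ on the opened outer parts. Put $\omega=\eps+\eps^{\delta-1/2}$, so that $\omega^2=o(\eps^{\delta-1/2})$. The function $f$ solves the eigenvalue equation on the support of $1-\theta$. Also $Q_0(\phi,\cdot)=0$. Hence, for all $u\in H^1$,
\begin{equation}\label{resid}
Q_v(f,u)=(Q_v-Q_0)(\phi,\theta u)+Q_0(\chi w,\theta u)+O(\omega^2\|u\|_{H^1}).
\end{equation}
In particular, $|Q_v(f,u)|\le C\omega\|u\|_{H^1}$. Taking $u=f$, we obtain
\[
Q_v(f,f)=\pm\eps B+\kappa\,\eps^{\delta-1/2}\sum_{j\in J}\nu(D_j)\,I_j+o(\eps^{\delta-1/2}),
\]
where $B$ is a constant and $I_j=Q_0(\chi h^\delta,\theta\phi)$ is computed in the $j$-th collar.

Both $\phi$ and $h^\delta$ are eigenfunctions, so Green's formula gives
\[
I_j=\int_{r=2R}h^{2\delta}\,\partial_n(\phi/h^\delta),
\]
where $\partial_n$ is the normal derivative in the direction of increasing $r$. The average of $\phi/h^\delta$ over $x$ is a positive multiple of
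\[
\int_D\big((y-\Im\xi)^2+h^2\big)^{1/2-\delta}\,d\nu(\xi).
\]
For $r\ge R$, this decreases strictly along rays in the $(y,h)$-plane. So $I_j<0$. Choosing the sign for which $\pm B\ge0$, we find
\[
Q_v(f,f)\ge c\,\eps^{\delta-1/2}.
\]

Finally, write $f=a\phi_v+f^\perp$, where $\phi_v$ is the normalized first eigenfunction of $M_{\rho_v}$ and $f^\perp$ is orthogonal to it. By the uniform spectral gap and \eqref{resid},
\[
c\|f^\perp\|_{H^1}^2\le Q_v(f^\perp,f^\perp)=Q_v(f,f^\perp)\le C\omega\|f^\perp\|_{H^1}.
\]
Thus $Q_v(f^\perp,f^\perp)=O(\omega^2)$, and
\[
a^2\big(\lambda_0(M_{\rho_v})-\lambda\big)=Q_v(f,f)-Q_v(f^\perp,f^\perp)>0
\]
for small $\eps$. Hence $\delta(\rho_v)<\delta$, which proves (3).

\end{document}
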